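\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\bm}{\mathbf m}
\newcommand{\Mr}{\M^{1/r,\bm}}
\newcommand{\ce}{\mathcal E}
\newcommand{\co}{\mathcal O}
\newcommand{\cv}{c^{1/r}}
\newcommand{\nc}{\mathbb C}
\newcommand{\nz}{\mathbb Z}
\newcommand{\sD}{\mathsf D}
\newcommand{\ctop}{c_{\mathrm{top}}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cor}[1]{\langle #1\rangle}
\newcommand{\ccor}[1]{\langle\langle #1\rangle\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\addtocounter{section}{-1}

\title[The Witten conjecture on components and strata]
{The Generalized Witten Conjecture on Components and Strata of the
Moduli Space of Higher Spin Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

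\begin{abstract}
The generalized Witten conjecture computes the descendant integrals of
the $r$-spin virtual class, summed over the components of the moduli
space of $r$-spin curves. We compute these integrals, for all $r$ and
in all genera, on each connected component of the moduli space and of
each of its boundary strata. The answer involves the Gelfand--Dickey
hierarchy and, for even $r$, the Drinfeld--Sokolov hierarchy of type
$D_{r/2+1}$. This determines the pairing of the virtual class with
every tautological class of the moduli space of $r$-spin curves. We
also prove that the virtual class is itself tautological in genus at
most one, and that this fails for every $r\ge3$ in every genus $g\ge2$.
\end{abstract}
\maketitle

\section{Introduction}

Kontsevich's theorem \cite{Ko} describes the intersection numbers of
the $\psi$ classes on $\M_{g,n}$ by means of the KdV hierarchy. Witten
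\cite{W} proposed that the Gelfand--Dickey hierarchy $\mathrm{KdV}_r$
plays the same role for curves with an $r$-th root of the canonical
bundle. Jarvis, Kimura, and Vaintrob \cite{JKV} made this precise in
terms of a virtual class $\cv$ on the moduli space $\Mr_{g,n}$ of
$r$-spin curves, and proved the conjecture in genus zero and for $r=2$.
The class was then constructed in all genera by Polishchuk and Vaintrob
\cite{PV,Po1}, and the conjecture was proved by Faber, Shadrin, and
Zvonkine \cite{FSZ}. Pandharipande, Pixton, and Zvonkine \cite{PPZ}
showed that the pushforward of $\cv$ to $\M_{g,n}$ is tautological and
computed it from Teleman's theorem \cite{Te}.

These higher genus results see $\cv$ only after a sum over all roots
on a given curve. But $\Mr_{g,n}$ is often disconnected, and its
boundary strata have still more components. In genus $g\ge2$ there may
be an even and an odd component, and in genus one there is a component
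for each divisor of $\gcd(r,\bm)$. The separate contributions were
found in \cite{JKV} for $r=2$ and for $g=n=1$. The problem of
describing $\cv$ before pushforward has been raised by Polishchuk
\cite{Po2} and by Pandharipande \cite{Pa}; an approach through
logarithmic geometry is begun in \cite{CJRS}.

In this paper we prove a form of the Witten conjecture for each
component of each stratum. Recall that the potential $\Phi$ of the
whole space corresponds to the solution of the Lax equations with
initial value $D^r-x$, where $D=\varepsilon\partial_x$ and
$\varepsilon^2=-1/r$. We show that for even $r$ the difference
$\Phi^{\mathrm{even}}-\Phi^{\mathrm{odd}}$ corresponds in the same way
to the initial value
\[
D^r-x+\frac{\varepsilon}{2}D^{-1},\qquad \varepsilon^2=-\frac1{2r}
\]
(Theorem~\ref{thm:parity}). In genus one, the potential of each
component is an explicit combination of $\Phi_1$ and
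$\log\partial_xu_0$, where $-u_0$ is the constant term of the
semiclassical Lax operator (Theorem~\ref{thm:one}). On the boundary,
the axioms of \cite{JKV} require the contributions of a Ramond node to
add up to zero. The individual contributions need not vanish, and we
find all of them (Theorem~\ref{thm:ramond}). Together these results
give the integral of $\cv$ against every tautological class of
$\Mr_{g,n}$ (Theorem~\ref{thm:main}).

One would like to go on and write $\cv$ itself as a tautological
class, as \cite{PPZ} does for its pushforward. We prove that this is
impossible for every $r\ge3$ and $g\ge2$, even when all components of
all strata are admitted as tautological (Theorem~\ref{thm:nontaut}).
We do not give a formula for $\cv$ in terms of other cycles.

Several ingredients come from earlier work. We use \cite{FSZ} for the
sum over all components. The field theory which we use to measure
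parity is the Fan--Jarvis--Ruan theory of $x^r+y^2$ with its smallest
admissible group. Up to completing a square, this is the singularity
$D^T_{r/2+1}$, which was related to the hierarchy of type $D$ in
\cite{FJR} and to that of type $B$ by Liu, Ruan, and Zhang \cite{LRZ}.
Thus the hierarchy in Theorem~\ref{thm:parity} is known, and the point
is that it separates the components. Weighting by parity leads to a
hierarchy of type $B$ for spin Hurwitz numbers as well \cite{GKL}. Our
genus-one formula refines that of Dijkgraaf and Witten \cite{DW}, and
the role of trivial roots on an elliptic subcurve appears in work of
Guo and Ross \cite{GR}. The cycles which detect the non-tautological
part of $\cv$ are those used by Schoen \cite{Sc} to represent Weil
classes.

The first section describes the components of the strata and the
monodromy at Ramond nodes. The second collects the facts we need about
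the virtual class and the genus-zero potential. The third treats genus
one, and the fourth treats parity. In the fifth section we compute the
contributions of Ramond strata, and in the sixth we decide in which
genera $\cv$ is tautological. The seventh section contains the refined
form of the Witten conjecture.

\section{Components and strata of the moduli space}

We work over $\nc$ and use cohomology with complex coefficients. We
assume $r\ge3$, since for $r=2$ the virtual class is $0$ or $\pm1$ on
each component \cite[\S4.5]{JKV}.

\subsection{Components}\label{sec:comp}

We recall some facts from \cite{J} and \cite[\S1]{JKV}. An $r$-spin
structure of type $\bm=(m_1,\dots,m_n)$ on a smooth pointed curve is a
line bundle $\ce$ with an isomorphism
$\ce^{\otimes r}\cong\omega(-\sum m_ip_i)$. If $r$ divides
$2g-2-\sum m_i$, there are $r^{2g}$ of them. Each determines a $d$-spin
structure $\ce_d$ for every divisor $d$ of $r$. On a stable curve,
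$\ce=\ce_r$ and the $\ce_d$ are torsion-free sheaves, and all of them
are part of the data. The stack $\Mr_{g,n}$ is smooth and proper. The
forgetful map $p:\Mr_{g,n}\to\M_{g,n}$ has degree $r^{2g-1}$, and in
local coordinates it raises the smoothing parameters of the nodes to
certain powers.

Let $d=\gcd(r,m_1,\dots,m_n)$. A nonempty space $\Mr_{g,n}$ is connected
if $g=0$, or if $g\ge2$ and $d$ is odd. If $d$ is even, then $\ce_2$ is a
theta characteristic, and the \emph{parity}
\[
\sigma=(-1)^{h^0(\ce_2)}
\]
is locally constant. For $g\ge2$ it distinguishes the two components.
If $g=1$, then $\ce_d$ is a $d$-torsion line bundle on a smooth curve,
and the components are distinguished by its order.

\subsection{Spin strata}

For a stable graph $\Gamma$, put $\M_\Gamma=\prod_v\M_{g(v),n(v)}$ and let
$\xi:\M_\Gamma\to\M_{g,n}$ be the gluing map.

\begin{df}
A \emph{spin stratum} over $\Gamma$ is a connected component $Z$ of the
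reduced fiber product $\M_\Gamma\times_{\M_{g,n}}\Mr_{g,n}$. It is smooth,
and it has maps $p_Z:Z\to\M_\Gamma$ and $\xi_Z:Z\to\Mr_{g,n}$. The
\emph{average} over $Z$ of a class $\gamma$ on $\Mr_{g,n}$ is
\[
[\gamma]_Z=\frac{1}{\deg p_Z}\,p_{Z*}\xi_Z^*\gamma\in H^\bullet(\M_\Gamma).
\]
A class on $\Mr_{g,n}$ is \emph{tautological} if it is a linear
combination of classes $\xi_{Z*}p_Z^*\gamma$, where $\gamma$ is a monomial
in $\psi$ and $\kappa$ classes.
\end{df}

The components of $\Mr_{g,n}$ are the spin strata over the graph without
edges. Tautological classes form a ring by the excess intersection
formula. This ring contains the Hodge classes and, by Chiodo's formula
\cite{Ch2}, the Chern character of $R\pi_*\ce$, where $\pi$ is the
universal curve.

A spin stratum decorates the two halves of each edge with the types
$m^\pm$ of the root on the two branches. Either $m^++m^-=r-2$, and the
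edge is \emph{Neveu--Schwarz}, or $m^+=m^-=r-1$, and the edge is
\emph{Ramond}. The sheaf $\ce_d$ is locally free at the node exactly
when $d$ divides $m^++1$. At a Ramond node the pullback of $\ce$ to the
normalization has type $-1$ on both branches.

Fix a general curve $C_0$ in $\M_\Gamma$ and a nearby smooth curve $C$.
Each spin structure $S$ on $C$ specializes to a point of a spin stratum
$Z(S)$. The structures giving a fixed decoration, if there are any,
form a torsor under the subgroup $H^1(C_0,\mu_r)$ of $H^1(C,\mu_r)$,
which has order $r^{2g-b_1(\Gamma)}$. Specialization commutes with the
action of this subgroup. The map $p$ is flat, and the multiplicity of a
point in a fiber is the number of structures specializing to it. Hence
\begin{equation}\label{eq:transfer}
\xi^*\bigl(r^{1-g}p_*\gamma\bigr)=r^{-g}\sum_S[\gamma]_{Z(S)}.
\end{equation}

\subsection{Regluing}\label{sec:reglue}

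An oriented edge of $\Gamma$ and a root of unity $\zeta\in\mu_r$ define a
line bundle $N$, obtained by regluing $\co$ by $\zeta$ at that node.
Replacing each $\ce_d$ by $\ce_d\otimes N^{r/d}$ will be called
\emph{regluing}. It gives an action of $H^1(\Gamma,\mu_r)$ on the spin
strata with a given decoration. If the parity is defined and $\ce_2$ is
locally free at the node, then regluing by a generator of $\mu_r$
reverses the parity \cite[\S4.5]{JKV}.

A character of $H^1(\Gamma,\mu_r)$ is a cycle $\chi$ with coefficients in
$\nz/r$. It assigns a value $\chi_h$ to each half $h$ of an edge. The
values on the two halves of an edge are opposite, and the values at
each vertex add up to zero.

\begin{lm}\label{lm:monodromy}
Let $\Gamma$ have at least one edge. Then $H^1(\Gamma,\mu_r)$ acts
transitively on the spin strata over $\Gamma$ whose edges are all Ramond.
Suppose that $\chi$ is trivial on their common stabilizer, and let $h$ be
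a half of an edge at a vertex $v$. Then
\begin{enumerate}
\item[(a)] $\chi_h+\chi_{h'}=0$ for every other half $h'$ of an edge at $v$;
\item[(b)] $2\chi_h=0$ if $g(v)>0$;
\item[(c)] $m_i\chi_h=0$ for every tail $i$ at $v$.
\end{enumerate}
\end{lm}

\begin{proof}
A general point of such a stratum consists of a root on each smooth
curve $C_v$, of type $-1$ at the branches of nodes, together with
gluings. The moduli space of the roots on $C_v$ is connected by
Section~\ref{sec:comp}, because one of the types is prime to $r$. The
gluings form one orbit. This proves transitivity.

Let $I$ be a set of special points of $C_v$, let $0\le g'\le g(v)$, and put
\[
\theta=2g'-1-\sum_{i\in I}m_i,
\]
where $m_i=-1$ at the branches of nodes. Take a curve $C'$ of genus $g'$
carrying the points of $I$, and a curve $C''$ of genus $g(v)-g'$ carrying
the others. Choose a further point on each, with local coordinates $x$
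and $y$. The degree conditions allow roots on $C'$ and $C''$ of types
$\theta-1$ at $x=0$ and $-\theta-1$ at $y=0$. These have local generators
$s'$ and $s''$ with $r$-th powers $x^\theta dx/x$ and $-y^{-\theta}dy/y$.
Form $C_v$ by the plumbing $xy=t$, and glue the roots by
$s'=t^{\theta/r}s''$.

When $t$ goes once around the origin, this gluing is multiplied by
$e^{2\pi i\theta/r}$. Rescaling the root on $C'$ moves this factor to the
branches of nodes in $I$. The resulting regluing therefore preserves the
stratum, so $\theta\sum_{h\in I}\chi_h=0$, the sum being over the halves of
edges in $I$. The choices $(g',I)=(0,\{h,h'\})$, $(1,\{h\})$, and
$(0,\{h,i\})$ give $\theta=1$, $2$, and $-m_i$, respectively.
\end{proof}

\section{The virtual class and the genus-zero potential}

\subsection{Properties of the virtual class}\label{sec:virtual}

The class $\cv$ of \cite{PV} is defined for a family of nodal curves with
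a rank-one torsion-free sheaf $\ce$ and a map $\ce^{\otimes r}\to\omega$
which is nonzero on every component of every fiber. It is an algebraic
class and commutes with base change. On $\Mr_{g,n}$ its complex degree is
\[
\sD=\frac1r\Bigl((r-2)(g-1)+\sum m_i\Bigr).
\]
We use the signs of \cite{JKV}. The following properties are proved in
\cite{PV,Po1}.
\begin{description}
\item[V1] If $H^0(\ce)=0$ on all fibers, then $\cv=\ctop((R^1\pi_*\ce)^*)$.
\item[V2] Along a Neveu--Schwarz node, $\cv$ is the pullback of the class
of the normalization at that node. For a disconnected curve it is the
product of the classes of the pieces.
\item[V3] Along a Ramond node, the pullbacks of $\cv$ by the $r$ regluings
at that node add up to zero. Also, $\cv=0$ if some $m_i=r-1$.
\item[V4] The class is compatible with forgetting a point of type $0$.
\end{description}
In view of V3 we take $0\le m_i\le r-2$, unless stated otherwise.

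We need one more case of the construction. Suppose that $A=\pi_*\ce$ is a
line bundle, that $B=R^1\pi_*\ce$ is a vector bundle, and that
$R\pi_*\ce=[A\xrightarrow{0}B]$. Suppose also that the map
$A^{r-1}\to B^*$ given by Serre duality embeds a subbundle, with quotient
$Q$. Then
\begin{equation}\label{eq:rankone}
\cv=(1-r)\,\ctop(Q).
\end{equation}
Indeed, by \cite{Ch1} the class is
$(-1)^{\sD}\operatorname{td}(B)/\operatorname{td}(A)$ times the Chern
character of the homology of a complex
$\operatorname{Sym}A^*\otimes\bigwedge B^*$. Here the differential is
exterior multiplication by the map $A^{r-1}\to B^*$. The homology is
$\operatorname{Sym}^{\le r-2}A^*\otimes A^{r-1}\otimes\bigwedge Q$, shifted
by one, and its term of degree $\sD=\operatorname{rk}Q$ gives
\eqref{eq:rankone}.

\subsection{The genus-zero potential}\label{sec:zero}

The classes $\Lambda_{g,n}(e_{m_1},\dots,e_{m_n})=r^{1-g}p_*\cv$ form a
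cohomological field theory (CohFT) with metric
$\eta(e_m,e_{m'})=\delta_{m+m',r-2}$. Its potential $\Phi=\sum\Phi_g$ is the
exponential generating function, in variables $t^m_a$, of the numbers
\[
\cor{\tau_{a_1,m_1}\cdots\tau_{a_n,m_n}}_g
=r^{1-g}\int_{\Mr_{g,n}}\cv\,\psi_1^{a_1}\cdots\psi_n^{a_n}.
\]
Double brackets denote derivatives of $\Phi_g$. We put $x=t^0_0$ and
$v^m=\ccor{\tau_{0,0}\tau_{0,r-2-m}}_0$. Define
\[
P(z)=z^r-\sum_{m=0}^{r-2}u_mz^m\quad\text{by}\quad
v^{r-2-m}=-\frac r{m+1}\res P^{(m+1)/r},
\]
where $\res$ is the coefficient of $z^{-1}$. The genus-zero theorem of
\cite[\S7]{JKV} states that
\begin{equation}\label{eq:dkdv}
\frac{\partial P}{\partial t^m_a}
=\frac{k_{a,m}}r\bigl\{(P^{a+\frac{m+1}r})_+,P\bigr\},\qquad
k_{a,m}=\frac{(-1)^ar^{a+1}}{\prod_{i=0}^a(ir+m+1)},
\end{equation}
where $\{f,g\}=f_zg_x-f_xg_z$. The map $e_m\mapsto-\partial P/\partial v^m$
identifies the Frobenius algebra at $v$ with $\nc[z]/(P')$.

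The topological recursion relation says that the vector fields
\begin{equation}\label{eq:trrfield}
V_{a,m}=\frac{\partial}{\partial t^m_{a+1}}
-\sum_\mu\ccor{\tau_{a,m}\tau_{0,r-2-\mu}}_0\frac{\partial}{\partial t^\mu_0}
\end{equation}
annihilate the genus-zero two-point functions. Consequently these are
functions of $v$ alone, and $\partial v/\partial t_0^m=e_m\cdot\partial_xv$
\cite{DW}.

For a divisor $d>1$ of $r$, the \emph{$d$-locus} is defined by setting
$t^m_a=0$ whenever $d\nmid m$. For $s\in\nz/d$ put
\[
T_s=\sum_{m+1\equiv s\ (\mathrm{mod}\ d)}\ccor{\tau_{0,m}\tau_{0,r-2-m}}_0 .
\]

\begin{lm}\label{lm:trace}
On the $d$-locus, the map $e_m\mapsto\partial u_0/\partial v^m$ is a character
of the Frobenius algebra, and $T_s=T_0+u_0$ for all $s\ne0$.
\end{lm}

\begin{proof}
By the degree condition, $v^m=0$ on this locus unless $d\mid m$. Since $u_m$
is homogeneous of weight $r-m$ when $v^m$ has weight $r-m$, we have
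$P(z)=Q(z^d)$ for a polynomial $Q$. Thus $z=0$ is a critical point, and
evaluation there is the stated character.

The $e_m$ with $m+1\equiv s$ span the part of $\nc[z]/(z^{d-1}Q'(z^d))$ of
degree $s-1$ modulo $d$. As a module over $\nc[y]$, where $y=z^d$, this part
is $\nc[y]/(Q')$ for $s=0$ and $\nc[y]/(yQ')$ otherwise. For $d\mid m$, the
derivative $\partial T_s/\partial v^m$ is the trace of $e_m$ on this module.
So $T_s-T_0$ and $u_0$ have the same derivatives when $s\neq0$, and both
vanish at $v=0$.
\end{proof}

\section{The components in genus one}

Fix a divisor $d>1$ of $r$ and restrict to the $d$-locus. For $j\mid d$, let
$\Phi_1^{d,j}$ be the contribution to $\Phi_1$ of the open and closed
substacks on whose smooth curves $\ce_d$ has order $j$. When
$d=\gcd(r,\bm)$, these are the components of $\Mr_{1,n}$. Let $J(j)$ be the
number of elements of order $j$ in $(\nz/j)^2$.

\begin{thm}\label{thm:one}
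Put $G=\frac1{24}\log\partial_xu_0$. On the $d$-locus we have
\[
\Phi_1^{d,j}=\frac{J(j)}{d^2}\,(\Phi_1+G)-\delta_{j,1}\,G .
\]
\end{thm}

We first study the boundary. Let $\Gamma$ have one vertex of genus zero and
one loop. Write a $d$-torsion bundle on the nearby smooth curve as
$\beta=(s,s')\in(\nz/d)^2$, where $s$ is its monodromy along the vanishing
cycle, oriented so that $s\equiv m^++1$. Let $\alpha(\beta)$ be the generating
function of the numbers
\begin{equation}\label{eq:alpha}
\frac1r\sum_{S:\ \ce_d=\beta}\ \int_{\M_{0,n+2}}
[\cv]_{Z(S)}\,\psi_1^{a_1}\cdots\psi_n^{a_n}.
\end{equation}

\begin{lm}\label{lm:alpha}
We have $\alpha(\beta)=T_1/d-\delta_{\beta,0}\,u_0$.
\end{lm}

\begin{proof}
Consider the flat map $f:\Mr_{1,n}\to\M^{1/d,0}_{1,1}$ which keeps only
$\ce_d$ and the first point. Let $b$ be the cusp to which $\beta$ specializes.
The smoothing parameter of the node is the $w$-th power of a local
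coordinate at $b$, for some $w$. The $w$ bundles specializing to $b$ are
permuted by the local monodromy, so they give the same value of
\eqref{eq:alpha}. The count of multiplicities leading to
\eqref{eq:transfer} therefore shows that \eqref{eq:alpha} is the integral of
$\cv\prod\psi_i^{a_i}$ over the fiber $f^{-1}(b)$, up to a factor independent
of $\beta$. Fibers over a connected curve are homologous. Hence
$\alpha(\beta)=\alpha_j$ depends only on the order $j$ of $\beta$.

Each decoration of the loop arises from $r$ structures $S$. By V2 and V3,
\[
\sum_{s'\in\nz/d}\alpha(s,s')=T_s .
\]
If $s$ has order $j$, this equation contains $\alpha_j$ with a positive
coefficient, and otherwise only the $\alpha_{j'}$ with $j'$ a proper multiple
of $j$. The system thus has at most one solution. By
Lemma~\ref{lm:trace}, the stated formula is a solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
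On $\M_{1,n}$ we have $\psi_1=\lambda_1+\sum_{I\ni1}\delta_{0;I}$, where
$\delta_{0;I}$ is the divisor with a rational tail carrying $I$, and
$\lambda_1=\frac1{24}\xi_*1$ for the graph $\Gamma$ above. On $\delta_{0;I}$ the
type of the node on the elliptic side is divisible by $d$, and the order of
$\ce_d$ is read off on that side. So \eqref{eq:transfer} and V2 give
\begin{equation}\label{eq:trr1}
V_{a,m}\Phi_1^{d,j}=\frac{J(j)}{24}\frac{\partial\alpha_j}{\partial t^m_a},
\qquad
V_{a,m}\Phi_1=\frac1{24}\frac{\partial(dT_1-u_0)}{\partial t^m_a}.
\end{equation}
The second equation is the sum of the first over $j$.

Since $V_{a,m}u_0=0$, formula \eqref{eq:trrfield} gives
\[
V_{a,m}\,\partial_xu_0
=\sum_\mu\frac{\partial v^\mu}{\partial t^m_a}\,
 \frac{\partial u_0}{\partial t^\mu_0}
=\sum_\mu\frac{\partial v^\mu}{\partial t^m_a}\,
 \frac{\partial u_0}{\partial v^\mu}\,\partial_xu_0
=\frac{\partial u_0}{\partial t^m_a}\,\partial_xu_0 .
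\]
The middle equality uses the character of Lemma~\ref{lm:trace}. Thus
$V_{a,m}G=\frac1{24}\partial u_0/\partial t^m_a$. By \eqref{eq:trr1} and
Lemma~\ref{lm:alpha}, every $V_{a,m}$ with $d\mid m$ annihilates the difference
of the two sides of the theorem.

Both sides vanish when $t^m_a=0$ for all $a>0$. Indeed, $\sD<n$ in genus one,
and $\partial_xu_0=1$ there. Induction on the total descendant degree
completes the proof.
\end{proof}

For $d=r$, the coefficient of $t^0_1$ recovers the calculation on
$\M^{1/r,0}_{1,1}$ in \cite[\S4.4]{JKV}. We will also need to know where V1
fails in genus one.

\begin{lm}\label{lm:effective}
Let a stable $r$-spin curve of genus one have $H^0(\ce)\ne0$. Then $\ce$
restricts, modulo torsion, to the trivial bundle on the minimal subcurve of
genus one. All marked points and attaching points on this subcurve have type
$0$. In particular, if $d$ divides $r$ and $\bm$, the curve belongs to the
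substack with $j=1$.
\end{lm}

\begin{proof}
The $r$-th power of a nonzero section is a nonzero section of $\omega$. Such a
section vanishes on the rational trees and generates the dualizing sheaf of
the minimal subcurve. Its residues at the nodes of that subcurve are
nonzero, so these nodes are Ramond and the section of $\ce$ vanishes nowhere
on the subcurve. At a marked or attaching point of type $m$ the differential
vanishes to order at least $m$. Hence $m=0$.
\end{proof}

\section{Parity and a cohomological field theory}

In this section $r=2\ell$ is even. The classes $\sigma\cv$ do not define a
CohFT by themselves, because one state is missing.

\begin{prop}\label{prop:cft}
There is a CohFT $\Lambda^\sigma$ with basis $e_0,e_2,\dots,e_{r-2},\rho$, flat
identity $e_0$, and metric
\[
\eta(e_m,e_{m'})=\delta_{m+m',r-2},\qquad\eta(e_m,\rho)=0,\qquad\eta(\rho,\rho)=1,
\]
such that
\[
\Lambda^\sigma_{g,n}(e_{m_1},\dots,e_{m_n})=r^{1-g}p_*(\sigma\,\cv).
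\]
Its classes have degree $\sD$, where $\rho$ is counted as $m=\ell-1$. They
vanish unless $r$ divides $2g-2-\sum m_i$, where $\rho$ is counted as $m=-1$.
\end{prop}

\begin{proof}
We apply the construction of \cite[Theorems 4.1.8 and 4.2.2]{FJR} to the
polynomial $x^r+y^2$ and the group of order $r$ generated by
$\mathsf j=(e^{2\pi i/r},-1)$. It produces a homogeneous CohFT with flat
identity and central charge $(r-2)/r$. The states in the sector of a group
element are the invariant top forms in the Milnor ring of its fixed locus.

For even $m$, the element $\mathsf j^{m+1}$ fixes only the origin and gives a
state $e_m$ of degree $m/r$. For odd $m<r-1$ it fixes the $y$-axis, and $dy$ is
not invariant. The identity gives one even state $x^{\ell-1}dx\,dy$, of degree
$(\ell-1)/r$, and we rescale it to obtain $\rho$.

The moduli space of this theory parametrizes an $r$-th root of
$\omega_{\log}$ on an orbicurve, together with its $\ell$-th power. Up to gerbes
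it is our moduli space \cite{AJ}, and the two bundles correspond to $\ce$ and
$\ce_2$. This gives the divisibility condition. The virtual cycle is pulled
back from the one for the group $\mu_r\times\mu_2$, which is the product of the
cycles for $x^r$ and $y^2$. When all insertions are of the form $e_m$, these
factors are $\cv$ and $c^{1/2}$ by \cite{CLL}. Finally, $c^{1/2}=\sigma$ by
\cite[\S4.5]{JKV}, and the normalizing factor for a group of order $r$ is
$r^{1-g}$.
\end{proof}

The Frobenius manifold of type $D_{\ell+1}$ has the following description
\cite{DVV}, with $D_3=A_3$. Its points are the functions
\begin{equation}\label{eq:super}
\lambda(z)=P(z)+\varrho^2z^{-2},\qquad P(-z)=P(z).
\end{equation}
The flat coordinates are $v^0,v^2,\dots,v^{r-2}$ and $\varrho$. A tangent vector
$\partial$ is represented by $-\partial\lambda$. The metric and the cubic form
are obtained by multiplying two or three such functions and summing the
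residues against $r\,dz/\lambda'$ at the critical points.

\begin{thm}\label{thm:D}
The theory $\Lambda^\sigma$ is the homogeneous CohFT of type $D_{\ell+1}$, with
$e_m=\partial/\partial v^m$ and $\rho=(2r)^{-1/2}\partial/\partial\varrho$.
\end{thm}

\begin{proof}
Let $y$ be the coordinate along $\rho$. The primary genus-zero potential of
$\Lambda^\sigma$ is even in $y$ by the divisibility condition. It has weight
$2r+2$ when $v^m$ has weight $r-m$ and $y$ has weight $\ell+1$, so it contains no
multiple of $y^4$. Since $\sigma=1$ in genus zero, it has the form
$F+\frac12y^2\phi$, where $F$ is the primary part of $\Phi_0$ on the $2$-locus.

Apply the loop axiom of $\Lambda^\sigma$ in genus one. The trivial theta
characteristic is odd and the other three are even. By
\eqref{eq:transfer} and Lemma~\ref{lm:alpha} with $d=2$,
\[
T_1+\phi=3\alpha_2-\alpha_1=T_1+u_0 .
\]
Hence $\phi=u_0$.

For \eqref{eq:super}, the residue at $z=0$ shows that
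$\eta(\partial_\varrho,\partial_\varrho)=2r$, and that the cubic form on
$\partial_\varrho,\partial_\varrho,e_m$ equals $2r\,\partial u_0/\partial v^m$.
On the vectors $e_m$ only the residue at infinity contributes, and at
$\varrho=0$ it gives $F$. The two Frobenius manifolds therefore agree.

They are generically semisimple. All states have degree less than one, so a
shift of $\Lambda^\sigma$ to a semisimple point is a finite sum. Teleman's
theorem \cite[Theorem~1]{Te} determines the shifted theory from its Frobenius
manifold, and hence determines $\Lambda^\sigma$, as in \cite{PPZ}.
\end{proof}

In particular, for $g\ge2$ the pushforwards of $r^{1-g}\cv$ from the two
components are the tautological classes $\frac12(\Lambda\pm\Lambda^\sigma)$.

\section{Ramond strata}

A \emph{necklace} is a graph consisting of a single cycle of genus-zero
vertices, with tails attached. In genus zero, a root of type $(\bm,-1,r-1)$ has
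no sections \cite[\S4.3]{JKV}. Let $\Lambda^{\mathrm{ext}}(\bm)$ be the class
$r\,p_*\ctop((R^1\pi_*\ce)^*)$ on $\M_{0,n+2}$ for this type. These are among
the extended classes of Buryak, Clader, and Tessler \cite{BCT}. We write
$\bm_v$ for the types of the tails at a vertex $v$.

\begin{thm}\label{thm:ramond}
Let $Z$ be a spin stratum over a graph $\Gamma$ with at least one edge, and
suppose that all edges are Ramond. Put $d=\gcd(r,\bm)$.
\begin{enumerate}
\item If $\Gamma$ is a necklace, there are $d$ such strata, and $\ce_d$ is
generically trivial on exactly one of them, say $Z_0$. We have
\[
[\cv]_Z=(1-d\,\delta_{Z,Z_0})\bigotimes_v\Lambda^{\mathrm{ext}}(\bm_v).
\]
\item If $\Gamma$ is not a necklace and $d$ is odd, then $[\cv]_Z=0$.
\item If $\Gamma$ is not a necklace and $d$ is even, then
\[
[\cv]_Z=\sigma(Z)\bigotimes_v r^{-g(v)}
\Lambda^\sigma_{g(v),n(v)}(e_{\bm_v},\rho,\dots,\rho),
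\]
with one $\rho$ for each half of an edge at $v$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Here $H^1(\Gamma,\mu_r)=\mu_r$. By Lemma~\ref{lm:monodromy}(c) there are at
most $d$ strata. On a general curve, $\ce_d$ is a $d$-torsion point of
$\operatorname{Pic}^0=\nc^*$, and regluing produces all $d$ values. So there
are exactly $d$ strata.

If $Z\ne Z_0$, then V1 applies on all of $Z$ by Lemma~\ref{lm:effective}. Orient
the cycle, and let $\ce_v$ be the pullback of $\ce$ to $C_v$, twisted down at the
outgoing node. It has type $(\bm_v,-1,r-1)$. The fibers of $\ce$ at Ramond nodes
are torsion line bundles. The normalization sequence therefore gives
$R\pi_*\ce=\sum_vR\pi_*\ce_v$ in rational $K$-theory, and the formula follows.
By V3 the averages over the $d$ strata add up to zero, which gives the formula
for $Z_0$.

(2) Expand the function $\gamma\mapsto[\cv]_{\gamma Z}$ on $H^1(\Gamma,\mu_r)$ in
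characters. Any character $\chi$ which occurs satisfies
Lemma~\ref{lm:monodromy}, and by V3 all its values $\chi_h$ are nonzero. In
particular, every vertex carries at least two halves of edges. Since $\Gamma$
is not a necklace, some vertex has positive genus or carries at least three
halves of edges. By (b) or (a), $2\chi_h=0$ at that vertex. By (a) and
connectedness, this holds everywhere. So $r$ is even and $\chi_h=r/2$ for all
$h$, and (c) shows that all $m_i$ are even. If $d$ is odd, no character occurs.

(3) By the preceding argument only the character $\chi\equiv r/2$ can occur. By
Section~\ref{sec:reglue}, its value on $\gamma$ is $\sigma(\gamma Z)/\sigma(Z)$.
Hence $\sigma(Z)[\cv]_Z$ is independent of $Z$, and it remains to find its mean.

For any decorated graph $\Delta$ with even tails, let $E(\Delta)$ be
$r^{\sum g(v)}$ times the mean of $[\sigma\cv]_{Z(S)}$ over the structures $S$
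with that decoration. Put $E(\Delta)=0$ if there are none, and extend $E$
multiplicatively to disconnected graphs. We claim that
\begin{equation}\label{eq:claim}
E(\Delta)=\bigotimes_v\Lambda^\sigma_{g(v),n(v)},
\end{equation}
evaluated on $e_m$ for an even mark $m$, on $\rho$ for the mark $r-1$, and on $0$
for the other odd marks. We use induction on the number of edges, starting from
Proposition~\ref{prop:cft}.

Suppose that $\Delta$ has a Neveu--Schwarz edge with odd marks. Regluing there
preserves $\cv$ by V2 and reverses $\sigma$, so $E(\Delta)=0$. Suppose that it
has a Neveu--Schwarz edge with even marks. Then both $\cv$ and $\sigma$ come from
the normalization $\widetilde C_0$ at that node. Moreover,
$H^1(C_0,\mu_r)\to H^1(\widetilde C_0,\mu_r)$ is surjective. So cutting the edge
does not change $E(\Delta)$, and the induction hypothesis applies.

This proves \eqref{eq:claim} for all decorations of a given graph except the one
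whose edges are all Ramond. By \eqref{eq:transfer}, the left sides for all
decorations add up to $\xi^*\Lambda^\sigma_{g,n}$. So do the right sides, by the
gluing axioms. Hence \eqref{eq:claim} holds for the remaining decoration too.
\end{proof}

The necklace formula gives zero when $d=1$. In the other cases its factors have
a simple generating function.

\begin{prop}\label{prop:ext}
Let $R_{a,b}$ be the generating function of the descendant integrals of
$\Lambda^{\mathrm{ext}}$, with $\psi^a$ and $\psi^b$ at the points of types $-1$
and $r-1$. On the $d$-locus, for any divisor $d>1$ of $r$,
\[
R_{a,b}=\frac{u_0^{\,a+b+1}}{a!\,b!\,(a+b+1)} .
\]
\end{prop}

\begin{proof}
Consider $\alpha(0,s')$ in \eqref{eq:alpha}. Regluing permutes the values of $s'$
transitively, so by V2 the Neveu--Schwarz terms do not depend on $s'$. By
Theorem~\ref{thm:ramond}(1), the Ramond terms give $(1/d-\delta_{s',0})R_{0,0}$.
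Lemma~\ref{lm:alpha} now shows that $R_{0,0}=u_0$.

Next restrict $\Lambda^{\mathrm{ext}}$ to a divisor separating the two
distinguished points. If the node is Neveu--Schwarz, the factor containing the
point of type $r-1$ vanishes by V3. If the node is Ramond, then $\ce$ is an
extension of its restriction to that side by its restriction to the other side,
twisted down at the node. In this case we obtain the product of two classes
$\Lambda^{\mathrm{ext}}$. The boundary expression for a $\psi$ class in genus zero
therefore gives, for every derivative $\partial$ along the $d$-locus,
\[
\partial R_{a+1,b}=R_{a,0}\,\partial R_{0,b},\qquad
\partial R_{a,b+1}=R_{0,b}\,\partial R_{a,0}.
\]
The $R_{a,b}$ have no constant terms, so the formula follows by induction.
\end{proof}

\section{The virtual class and the tautological ring}

\begin{thm}\label{thm:nontaut}
Let $r\ge3$. If $g\le1$, then $\cv$ is tautological for every $\bm$. If $g\ge2$,
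$n=2g-2$, and $\bm=(1,\dots,1)$, then $\cv$ is not tautological. Even over the
locus of smooth curves, it is not the pullback of a cohomology class on
$\mathcal M_{g,n}$.
\end{thm}

\begin{proof}
The class $c_{\sD}((-R\pi_*\ce)^*)$ is tautological, and by V1 it agrees with $\cv$
where $H^0(\ce)=0$. This settles genus zero. In genus one the difference is an
algebraic class supported on the locus of Lemma~\ref{lm:effective}. That locus is
covered by spin strata over trees whose elliptic vertex carries the trivial root.
Each of these has the cohomology of a product $\M_{1,k}\times\prod\M_{0,k_i}$.
Since $\M_{0,k}$ has only tautological cohomology, and the even cohomology of
$\M_{1,k}$ is tautological \cite{Pe}, the difference is tautological.

Now let $g\ge2$, $n=2g-2$, and $\bm=(1,\dots,1)$, so that $\sD=g-1$. The moduli space
is connected. Hence the restriction of a tautological class to the locus of smooth
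curves is a pullback, and it suffices to prove the last assertion.

Fix a smooth curve $C$ of genus $g$. Let $Y$ be the stack of $r$-th roots of
$\omega_C(-\sum p_i)$, where $(p_1,\dots,p_n)\in C^n$ and the points may coincide.
Up to a gerbe, $Y$ is an \'etale Galois cover of $C^n$ with group
$K=\operatorname{Pic}(C)[r]$. Section~\ref{sec:virtual} gives a class $c\in H^n(Y)$.
It agrees with $\cv$ on the open substack $Y^\circ$ where the points are distinct.
We must show that $c|_{Y^\circ}$ is not $K$-invariant.

The locus in $C^n$ where $\sum p_i$ is a canonical divisor is finite over
$|\omega_C|=\mathbb P^{g-1}$. Its preimage in $Y$ is a disjoint union of copies
$Y_\beta$, indexed by $\beta\in K$ and permuted by $K$. On $Y_\beta$ we have
$\ce=\beta\boxtimes N$ with $N^r=\co(-1)$. Put $h=-c_1(N)$. The integral of $h^{g-1}$
over $Y_\beta$ is positive and independent of $\beta$.

If $\beta\ne0$, then V1 gives $c|_{Y_\beta}=h^{g-1}$. If $\beta=0$, then
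\eqref{eq:rankone} applies with $A=N$ and $B^*=H^0(\omega_C)\otimes N^{-1}$. The map
$A^{r-1}\to B^*$ is the tautological inclusion of $\co(-1)$, twisted by $N^{-1}$.
Therefore
\[
c|_{Y_0}=(1-r)\left[\frac{(1+h)^g}{1-(r-1)h}\right]_{g-1}=(1-r^g)\,h^{g-1}.
\]
The function $\beta\mapsto\int_{Y_\beta}c$ is thus a nonzero multiple of
$1-r^g\delta_{\beta,0}$. It follows that the $\chi$-isotypic part $c_\chi$ of $c$ is
nonzero for every nontrivial character $\chi$ of $K$.

Choose $\chi$ of order $r$. It corresponds to a local system
$\mathbb L^{\boxtimes n}$ on $C^n$, where $\mathbb L$ has rank one and order $r$. By
\cite[Corollaire 8.2.8]{De}, the kernel of $H^n(Y)\to H^n(Y^\circ)$ is spanned by the
Gysin images of the preimages of the diagonals $p_i=p_j$. The $\chi$-isotypic part of
each source is
\[
H^{n-2}\bigl(C^{n-1},\ \mathbb L^{2}\boxtimes\mathbb L^{\boxtimes(n-2)}\bigr).
\]
Since $r\ge3$, both $\mathbb L$ and $\mathbb L^2$ are nontrivial, and so have
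cohomology only in degree one. By the K\"unneth formula this group is zero. Hence
$c_\chi$ remains nonzero on $Y^\circ$.
\end{proof}

\section{Integrable hierarchies and the refined Witten conjecture}

\subsection{The hierarchy of type $D$}

Let $r=2\ell$. The total descendant potential of a simple singularity is a
$\tau$-function of the corresponding Drinfeld--Sokolov hierarchy \cite{GM,FGM,Wu}.
For type $D$ we use the scalar Lax form of the hierarchy and the normalization of its
$\tau$-function from \cite{LWZ}, and its semiclassical limit from \cite{DLZ}; see also
\cite{LRZ}. We need the following part of these results.

\begin{thm}\label{thm:DS}
Let $\Psi$ be the potential of the homogeneous CohFT of type $D_{\ell+1}$. There are
nonzero constants $\varepsilon$ and $c_j$, for odd $j>0$, with $c_1=1/\varepsilon$, and
an operator
\[
L=D^r+\frac12\sum_{i=1}^{\ell}D^{-1}\bigl(w_iD^{2i-1}+D^{2i-1}w_i\bigr)
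+D^{-1}\varrho D^{-1}\varrho,\qquad D=\varepsilon\partial_x,
\]
such that for even $m$ and $j=ar+m+1$,
\[
\frac{\partial L}{\partial t^m_a}=c_j\bigl[(L^{j/r})_+,L\bigr],\qquad
2\varepsilon\,\frac{\partial^2\Psi}{\partial x\,\partial t^m_a}=c_j\res L^{j/r}.
\]
Here $\res$ is the coefficient of $D^{-1}$. The function $\varrho$ is a constant
multiple of $\partial^2\Psi/\partial x\,\partial t^\rho_0$, and the semiclassical limit
of $L$ is the function \eqref{eq:super}.
\end{thm}

\subsection{The refined Witten conjecture}

For even $r$, let $\Phi^{\mathrm{even}}$ and $\Phi^{\mathrm{odd}}$ be the contributions
of the loci $\sigma=1$ and $\sigma=-1$ to $\Phi$ on the $2$-locus. Their sum is the
restriction of the $\mathrm{KdV}_r$ potential \cite{FSZ}.

\begin{thm}\label{thm:parity}
Let $r\ge4$ be even, $\varepsilon^2=-1/(2r)$, and $D=\varepsilon\partial_x$. Let $L$ be
the solution of
\[
\varepsilon\frac{\partial L}{\partial t^m_a}
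=\frac{k_{a,m}}r\bigl[(L^{a+\frac{m+1}r})_+,L\bigr],\qquad m=0,2,\dots,r-2,
\]
which equals $D^r-x+\frac\varepsilon2D^{-1}$ when all variables other than $x$ vanish.
Then $\Phi^{\mathrm{even}}-\Phi^{\mathrm{odd}}$ is the unique series $\Psi$ without
constant term such that
\[
\frac{\partial^2\Psi}{\partial x\,\partial t^m_a}=-k_{a,m}\res L^{a+\frac{m+1}r}
\]
and
\[
\frac{\partial\Psi}{\partial x}=\frac12\sum_mt_0^mt_0^{r-2-m}
+\sum_{a,m}t^m_{a+1}\frac{\partial\Psi}{\partial t^m_a}.
\]
\end{thm}

\begin{proof}
By Proposition~\ref{prop:cft} and Theorem~\ref{thm:D}, the difference is the potential
of Theorem~\ref{thm:DS} with all $t_a^\rho$ set to zero. That potential is even in the
variables $t_a^\rho$, so $\varrho=0$ there. The semiclassical limit of $L$ is then the
polynomial $P$ of Section~\ref{sec:zero}.

Comparison with \eqref{eq:dkdv} gives $\varepsilon c_j=k_{a,m}/r$. Comparison with
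$v^{r-2}=-r\res P^{1/r}$ gives $1/(2\varepsilon^2)=-r$. Hence
$c_j/(2\varepsilon)=-k_{a,m}$. The sign of $\varepsilon$ does not affect the resulting
equations.

The last equation of the theorem is the string equation of $\Lambda^\sigma$. When only
$x$ is nonzero, it gives $\partial^2\Psi/\partial x\,\partial t_0^m=\delta_{m,r-2}\,x$.
The residues of $L^{1/r},L^{3/r},\dots,L^{(r-1)/r}$ determine $w_\ell,\dots,w_1$
successively, and we find $w_\ell=\dots=w_2=0$ and $w_1=-x$. The initial value is
therefore
\[
D^r-\tfrac12(D^{-1}xD+x)=D^r-x+\tfrac\varepsilon2D^{-1}.
\]

The difference of two solutions $\Psi$ is annihilated by $\partial_x$, and hence by
$\sum t^m_{a+1}\partial/\partial t^m_a$. The kernel of this derivation consists of the
constants, which proves uniqueness.
\end{proof}

We can now combine our results.

\begin{thm}\label{thm:main}
For all $r\ge3$, $g$, and $\bm$, the integral of $\cv$ against any tautological class of
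$\Mr_{g,n}$ is determined by the $\mathrm{KdV}_r$ potential and, if $r$ is even, the
potential of type $D_{r/2+1}$.

More precisely, let $Z$ be a spin stratum, and let $Z_1,\dots,Z_s$ be the spin strata
obtained by cutting its Neveu--Schwarz edges. Then
\[
[\cv]_Z=[\cv]_{Z_1}\otimes\dots\otimes[\cv]_{Z_s}.
\]
A factor with edges is given by Theorem~\ref{thm:ramond} and
Proposition~\ref{prop:ext}. For a factor without edges, the descendant integrals are
given by the $\mathrm{KdV}_r$ potential if its moduli space is connected. Otherwise they
are given by Theorem~\ref{thm:one} in genus one and by Theorem~\ref{thm:parity} in higher
genus.
\end{thm}

\begin{proof}
The stratum $Z$ maps properly onto $\prod Z_i$ with finite fibers, and by V2 its class is
the pullback of the product of the classes of the $Z_i$. This gives the product formula.
Every edge of $Z_i$ is Ramond, so the listed cases are exhaustive by
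Section~\ref{sec:comp}. The integral of $\cv$ against
$(\deg p_Z)^{-1}\xi_{Z*}p_Z^*\gamma$ is $\int_{\M_\Gamma}\gamma\,[\cv]_Z$. Finally, by V4,
$\kappa$ classes can be traded for $\psi$ classes at additional points of type $0$.
\end{proof}

In particular, this determines the contribution of each component to the very large
phase space potential of \cite[\S5]{JKV}, which includes the Chern characters of the
Hodge bundle and of $R\pi_*\ce$.

\begin{ex}
One-point numbers can be read off from the initial value of $L$, using the string
equation and the identity
\[
e^{s(Q(D)-x)}=e^{-sx}\exp\Bigl(\frac1\varepsilon\int_{D-s\varepsilon}^{D}Q(z)\,dz\Bigr).
\]
For even $r\ge4$, Theorem~\ref{thm:parity} gives
$\cor{\tau_{1,0}}_1^{\mathrm{even}}-\cor{\tau_{1,0}}_1^{\mathrm{odd}}=(r+2)/48$, in
agreement with Theorem~\ref{thm:one}. In genus two, the known number
\[
\cor{\tau_{3,2}}_2=\frac{(2r+1)(r-1)(r-3)}{5760\,r}
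\]
splits as
\[
\cor{\tau_{3,2}}_2^{\mathrm{even}}=\frac{(2r+1)(r-4)}{9216},\qquad
\cor{\tau_{3,2}}_2^{\mathrm{odd}}=\frac{(2r+1)(r^2-4r+8)}{15360\,r}.
\]
\end{ex}

\begin{thebibliography}{99}

\bibitem{AJ} D.~Abramovich and T.~Jarvis, \emph{Moduli of twisted spin curves},
Proc. Amer. Math. Soc. \textbf{131} (2003).

\bibitem{BCT} A.~Buryak, E.~Clader, and R.~Tessler, \emph{Closed extended $r$-spin
theory and the Gelfand--Dickey wave function}, J. Geom. Phys. \textbf{137} (2019).

\bibitem{CLL} H.-L.~Chang, J.~Li, and W.-P.~Li, \emph{Witten's top Chern class via
cosection localization}, Invent. Math. \textbf{200} (2015).

\bibitem{CJRS} Q.~Chen, F.~Janda, Y.~Ruan, and A.~Sauvaget, \emph{Towards logarithmic
GLSM: the $r$-spin case}, arXiv:1805.02304.

\bibitem{Ch1} A.~Chiodo, \emph{The Witten top Chern class via $K$-theory},
J. Algebraic Geom. \textbf{15} (2006).

\bibitem{Ch2} A.~Chiodo, \emph{Towards an enumerative geometry of the moduli space of
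twisted curves and $r$th roots}, Compos. Math. \textbf{144} (2008).

\bibitem{De} P.~Deligne, \emph{Th\'eorie de Hodge, III}, Publ. Math. IH\'ES
\textbf{44} (1974).

\bibitem{DVV} R.~Dijkgraaf, H.~Verlinde, and E.~Verlinde, \emph{Topological strings in
$d<1$}, Nuclear Phys. B \textbf{352} (1991).

\bibitem{DW} R.~Dijkgraaf and E.~Witten, \emph{Mean field theory, topological field
theory, and multi-matrix models}, Nuclear Phys. B \textbf{342} (1990).

\bibitem{DLZ} B.~Dubrovin, S.-Q.~Liu, and Y.~Zhang, \emph{Frobenius manifolds and central
invariants for the Drinfeld--Sokolov bihamiltonian structures}, Adv. Math.
\textbf{219} (2008).

\bibitem{FSZ} C.~Faber, S.~Shadrin, and D.~Zvonkine, \emph{Tautological relations and the
$r$-spin Witten conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{43} (2010).

\bibitem{FJR} H.~Fan, T.~Jarvis, and Y.~Ruan, \emph{The Witten equation, mirror symmetry,
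and quantum singularity theory}, Ann. of Math. \textbf{178} (2013).

\bibitem{FGM} E.~Frenkel, A.~Givental, and T.~Milanov, \emph{Soliton equations, vertex
operators, and simple singularities}, Funct. Anal. Other Math. \textbf{3} (2010).

\bibitem{GKL} A.~Giacchetto, R.~Kramer, and D.~Lewa\'nski, \emph{A new spin on Hurwitz
theory and ELSV via theta characteristics}, arXiv:2104.05697.

\bibitem{GM} A.~Givental and T.~Milanov, \emph{Simple singularities and integrable
hierarchies}, Progr. Math. \textbf{232}, Birkh\"auser, 2005.

\bibitem{GR} S.~Guo and D.~Ross, \emph{Genus-one mirror symmetry in the Landau--Ginzburg
model}, Algebr. Geom. \textbf{6} (2019).

\bibitem{J} T.~Jarvis, \emph{Geometry of the moduli of higher spin curves},
Internat. J. Math. \textbf{11} (2000).

\bibitem{JKV} T.~Jarvis, T.~Kimura, and A.~Vaintrob, \emph{Moduli spaces of higher spin
curves and integrable hierarchies}, Compositio Math. \textbf{126} (2001),
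arXiv:math/9905034.

\bibitem{Ko} M.~Kontsevich, \emph{Intersection theory on the moduli space of curves and
the matrix Airy function}, Comm. Math. Phys. \textbf{147} (1992).

\bibitem{LRZ} S.-Q.~Liu, Y.~Ruan, and Y.~Zhang, \emph{BCFG Drinfeld--Sokolov hierarchies
and FJRW-theory}, Invent. Math. \textbf{201} (2015).

\bibitem{LWZ} S.-Q.~Liu, C.-Z.~Wu, and Y.~Zhang, \emph{On the Drinfeld--Sokolov
hierarchies of $D$ type}, Int. Math. Res. Not. (2011), arXiv:0912.5273.

\bibitem{Pa} R.~Pandharipande, \emph{Cohomological field theory calculations},
Proc. ICM 2018, arXiv:1712.02528.

\bibitem{PPZ} R.~Pandharipande, A.~Pixton, and D.~Zvonkine, \emph{Relations on
$\M_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{Pe} D.~Petersen, \emph{The structure of the tautological ring in genus one},
Duke Math. J. \textbf{163} (2014).

\bibitem{Po1} A.~Polishchuk, \emph{Witten's top Chern class on the moduli space of higher
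spin curves}, Frobenius manifolds, Aspects Math. \textbf{E36}, Vieweg, 2004.

\bibitem{Po2} A.~Polishchuk, \emph{Moduli spaces of curves with effective $r$-spin
structures}, Contemp. Math. \textbf{403} (2006).

\bibitem{PV} A.~Polishchuk and A.~Vaintrob, \emph{Algebraic construction of Witten's top
Chern class}, Contemp. Math. \textbf{276} (2001).

\bibitem{Sc} C.~Schoen, \emph{Hodge classes on self-products of a variety with an
automorphism}, Compositio Math. \textbf{65} (1988).

\bibitem{Te} C.~Teleman, \emph{The structure of 2D semi-simple field theories},
Invent. Math. \textbf{188} (2012).

\bibitem{W} E.~Witten, \emph{Algebraic geometry associated with matrix models of
two-dimensional gravity}, Topological methods in modern mathematics, Publish or Perish,
1993.

\bibitem{Wu} C.-Z.~Wu, \emph{A remark on Kac--Wakimoto hierarchies of $D$-type},
J. Phys. A \textbf{43} (2010).

\end{thebibliography}

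\end{document}
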